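\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Birkhoff's disks above the first critical energy]{Birkhoff's disks between the first two critical energies of the restricted three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Birkhoff conjecture, recently proved, says that below the first critical energy of the planar circular restricted three-body problem the retrograde orbit bounds a disk-like global surface of section. We show that these disks persist up to the second critical energy, for every mass parameter. Each primary has a symmetric retrograde orbit that bounds an explicit disk transverse to the flow, and every other orbit either crosses the two disks infinitely often or is eventually trapped in the neck between the primaries. For equal masses we also prove that the trapped orbits are exactly those converging to the Lyapunov orbit. The proofs use neither holomorphic curves nor numerical integration.
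\end{abstract}

\maketitle

\section{Introduction}
Birkhoff \cite{B} found a retrograde periodic orbit around each primary of the restricted three-body problem at all energies below the first critical value. He conjectured that it bounds a disk-like global surface of section. This was first confirmed in perturbative situations, by McGehee \cite{McG} and in \cite{AFFHvK}. The latter paper relies on the holomorphic curve theory of Hofer, Wysocki and Zehnder \cite{HWZ}.

Joung and van Koert \cite{JvK} combined this theory with validated numerics. They proved the conjecture around the heavier primary for all masses and Jacobi energies in $[2.1,2.1+10^{-6}]$. Liu and Salom\~ao \cite{LS1} treated all subcritical energies for nearly equal masses. Computer-assisted proofs of the full conjecture have now appeared in \cite{LS3} and \cite{X}.

The motion remains bounded up to the second critical value, but a neck now joins the two primaries. Liu and Salom\~ao have constructed $3$-$2$-$3$ foliations, whose leaves include disks bounded by the retrograde orbits, in two parts of this range. One consists of energies sufficiently close to the first critical value \cite{LS1,LS3}. The other consists of sufficiently small mass ratios \cite{LS2}. In this paper we construct the disks on the whole range.

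To state the results, fix a {\bf mass parameter} $\mu\in(0,1)$ and let
\[
H=\frac12|p|^2+q_1p_2-q_2p_1-\frac{1-\mu}{|q+\mu|}-\frac{\mu}{|q-1+\mu|}.
\]
Write $H(L_1)<H(L_2)$ for the two smallest critical values, and assume throughout that
\begin{equation}\label{eq:window}
H(L_1)<-c<H(L_2).
\end{equation}
Let $\Sigma$ be the component of $H^{-1}(-c)$ over the bounded Hill's region, with collisions regularized. Let $r,\rho$ be the distances to the primaries and $v=|\dot q|$ the speed. On the segment between the primaries, $r\rho v^2$ takes the value $\frac12\min(\mu,1-\mu)$ at exactly two points. The hyperbola branches $r-\rho=\mathrm{const}$ through these points cut the Hill's region along two arcs, the {\bf walls}, into a {\bf neck} and two {\bf lobes}. Accordingly $\Sigma=\Sigma_1\cup\mathcal N\cup\Sigma_2$. A {\bf Birkhoff disk} for a periodic orbit $\gamma$ is an immersed closed disk whose boundary covers $\gamma$ twice, and whose interior is embedded, disjoint from $\gamma$ and transverse to the flow.

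\begin{theorem}\label{thm:main}
Let $\mu\in(0,1)$ and let $c$ satisfy \eqref{eq:window}. For $i=1,2$, the interior of $\Sigma_i$ contains a symmetric retrograde periodic orbit $\gamma_i$, crossing the $q_1$-axis exactly twice, and a Birkhoff disk $\mathcal D_i$ for $\gamma_i$, such that:
\begin{enumerate}
\item there is $t_0>0$ such that every orbit segment of duration $t_0$ in $\Sigma_i$ meets $\mathcal D_i$;
\item an orbit that leaves $\mathcal N$ into $\Sigma_i$ meets $\mathcal D_i$ before it can return to $\mathcal N$.
\end{enumerate}
Hence, in each time direction, an orbit other than $\gamma_1,\gamma_2$ either crosses $\mathcal D_1\cup\mathcal D_2$ infinitely often or converges to the maximal invariant set $\mathcal K$ of $\mathcal N$. This set is compact and non-empty, and lies in the interior of $\mathcal N$.
\end{theorem}

The energy range is the largest possible for a compact component containing both primaries, since above $H(L_2)$ that component is unbounded. For equal masses we can also identify $\mathcal K$.

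\begin{theorem}\label{thm:equal}
Let $\mu=1/2$ and let $c$ satisfy \eqref{eq:window}. Then $\mathcal K$ is a single hyperbolic periodic orbit, the continuation of the Lyapunov orbit of $L_1$. Every orbit outside its stable manifold, other than $\gamma_1,\gamma_2$, crosses $\mathcal D_1\cup\mathcal D_2$ infinitely often in forward time.
\end{theorem}

\begin{remark}
We expect Theorem~\ref{thm:equal} to hold for every $\mu$, but we have not proved this. In their ranges of parameters, \cite{LS1,LS2,LS3} give more than we do, namely whole foliations and homoclinic orbits. We make no claim about direct orbits, which are also studied in \cite{JvK}.
\end{remark}

The disks come from comparing the velocity of an orbit with the velocity of $\gamma_i$ at the same longitude. In Levi-Civita coordinates, the argument of the difference turns out to increase along every orbit in $\Sigma_i$, and $\mathcal D_i$ is a level set of this angle. The angle is modelled on the mean longitude of the Kepler problem. Several other ingredients are classical. Isolating the neck by convex walls goes back to Conley \cite{C}, see also \cite{Mo}. Integrating the Coriolis force along an orbit is Birkhoff's device \cite{B}. Fourier majorants were used by Lyapunov and Wintner for Hill's orbit, see \cite{W}. The usefulness of elliptic coordinates near the neck is shown in \cite{LS1}.

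Section~\ref{sec:prelim} sets up coordinates and describes the Hill's region. Section~\ref{sec:proofs} contains the proofs of the theorems. The estimates on the neck are proved in the appendix. All numerical inequalities concern explicit elementary functions and can be checked with a calculator.

\section{Preliminaries}\label{sec:prelim}
Put $m=1-\mu$, $\delta=m^{1/3}$, $z=\overline{q+\mu}=re^{i\theta}$ and $\rho=|z-1|$. The primary of mass $m$ is at the origin, and retrograde motion is clockwise. The equations of motion are $\ddot z+2i\dot z=\frac12\nabla v^2$ and $|\dot z|=v$, where
\begin{equation}\label{eq:v}
v^2=2m\phi(r)+2\mu\phi(\rho)-C=\frac{2m}r-K+r^2+2\mu\sum_{l\ge2}r^lP_l(\cos\theta).
\end{equation}
Here $\phi(r)=r^2/2+1/r$, $C=2c+m\mu$ and $K=C-3\mu$. The $P_l$ are the Legendre polynomials, and the series converges for $r<1$. The equations are invariant under the reversal $z(t)\mapsto\bar z(-t)$. The map $z\mapsto1-z$ exchanges the primaries, so it suffices to study the lobe at the origin for all $m\in(0,1)$. We set
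\[
D=-\partial_r(rv^2),\qquad T=\tfrac12\partial_\theta v^2=-\mu(\rho^{-3}-1)\,r\sin\theta .
\]

\subsection{Levi-Civita and elliptic regularization}
The Levi-Civita coordinate and time are given by $z=Z^2$ and $dt=2r\,d\sigma$. Elliptic coordinates are given by $Z=\sin\frac12(\xi+i\eta)$. We abbreviate
\[
a=\sin^2\tfrac\xi2,\quad e=\sinh^2\tfrac\eta2,\quad j=a(1-a),\quad k=e(1+e).
\]
Then $r=a+e$, $\rho=1-a+e$ and $J:=r\rho=j+k$. With $U=Jv^2$ and $dt=J\,d\tau$, the equations become
\begin{equation}\label{eq:ell}
\xi''=\tfrac12U_\xi+2J\eta',\qquad \eta''=\tfrac12U_\eta-2J\xi',\qquad \xi'^2+\eta'^2=U .
\end{equation}
Note that $U_\xi=\sqrt j\,U_a$ for $0\le\xi\le\pi$. With $\beta=1-2m$ we have $U=u(a)-kB(a,e)$, where
\begin{equation}\label{eq:uB}
\begin{gathered}
u=2m(1-a)-Kj+a^3(3-2m-a),\qquad B_0=K-2m+\beta a^2(3-2a),\\
B=B_0+\frac e{1+e}\Big(2m+\beta a(3-3a+2a^2+2e)-e(3-2m+e)\Big),\\
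\partial_a(kB)=\beta e(6j+3e+2e^2).
\end{gathered}
\end{equation}
Exchanging the primaries replaces $a$ by $1-a$. It leaves $j,k,u,B_0,B,U$ unchanged as functions of position.

\subsection{The range of parameters}
On the negative axis, $v^2+K=2m/r+r^2+2\mu r^2/(1+r)$. This convex function attains its minimum $\bar K(m)$ at a point $\bar r$, which increases with $m$ and satisfies $m/3\le\bar r^3\le m$. Condition \eqref{eq:window} means that $v^2>0$ on $(0,1)$ and that $K>\bar K$ for both primaries. The function $\bar K$ is concave, being a minimum of affine functions of $m$. Rescaling $r$ by $\delta$ shows that $\bar K/\delta^2$ is decreasing. We will use the following values.
\begin{equation}\label{eq:table}
\begin{array}{c|cccccccc}
m&0.005&0.025&0.07&0.15&0.2&0.27&0.35&0.5\\\hline
\bar r\le&0.124&0.217&0.315&0.421&0.472&0.533&0.595&0.699\\
\bar K\ge&0.123&0.352&0.684&1.101&1.312&1.567&1.819&2.206
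\end{array}
\end{equation}
Define $n>2$ by $(n-2)^3/n=K^3/m^2$, and put
\[
\eps=1/n,\qquad r_*=\delta n^{-2/3},\qquad \zeta_l=\mu\eps^2r_*^{\,l-2}.
\]
If the sum in \eqref{eq:v} is dropped, then $r_*$ and $n$ are the radius and the mean motion of the circular retrograde orbit.

\begin{lemma}\label{lem:param}
\begin{enumerate}
\item We have $8\le n\le12.75$. Moreover, $n\ge9.1$ if $\mu\ge0.07$, and $n\ge9.38$ if $\mu\ge1/2$.
\item Let $\bar\zeta_2=0.0085$, $\bar\zeta_3=0.00121$, $\bar\zeta_4=0.00021$ and $\bar\zeta_l=0.000037\cdot4^{5-l}$ for $l\ge5$. Then $\zeta_l\le\bar\zeta_l$ for all $l$, $n\zeta_2\le0.092$, and $n\zeta_l\le9.4\,\bar\zeta_l$ for $l\ge3$.
\item On the circle $r=0.47\delta$ we have $v\le1.221\delta$, and $v\le1.053\delta$ if $n\ge10.5$.
\item The radius $r_*$ of the lighter primary is at most that of the heavier one.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\le0.07,\,0.15,\,0.2,\,0.35,\,0.5$, the table gives $n\ge10.9,\,10.5,\,10.3,\,9.8,\,9.38$, respectively, and $K\ge3.5\delta^2$. For $\mu\le1/2$, the condition at the other primary reads $K>\bar K(\mu)+3-6\mu$. By concavity, $K\ge3+3.7\mu$ for $\mu\le0.07$, and $K\ge3.436-2.461\mu\ge3.41\delta^2$ for $0.07\le\mu\le1/2$. Since $v^2(0.65\delta)>0$ and $1-\delta^3\le1.3(1-0.65\delta)$, we have $K<4.598\delta^2$. This proves (1). The same bounds on $n$ give (2), because $\zeta_l=\mu\delta^{l-2}n^{-2(l+1)/3}$ and $r_*\le1/4$.

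On the circle in (3), $v^2/\delta^2\le4.4763+0.4418\,\mu/(1-0.47\delta)-K/\delta^2$. Now use $\mu/(1-0.47\delta)\le\min(1.16,\mu/0.53)$ and the bounds on $K$. If $n\ge10.5$, then $K\ge3.881\delta^2$.

Finally, $r_*$ solves $m/r-2\sqrt{mr}-3m=C-3$. The left side decreases in $r$. It increases in $m$ as long as $r\le1/4$ and $m\ge64r^3$. This gives (4).
\end{proof}

\subsection{Hill's region}
The following proposition is proved in the appendix.

\begin{proposition}\label{prop:neck}
Let $m\le1/2$, and put $s=u/2m$.
\begin{enumerate}
\item The function $u$ is strictly convex on $[0,1]$, and $s=1/4$ at exactly two points $a_\pm$. They satisfy $0.294\delta\le a_-\le0.49\delta$ and $0.746\delta\le a_+\le\min(\frac34,1.05\delta)$. At either point, let $\rho_w$ be the distance to the primary beyond the neck, and $\mu_w$ its mass. Then
\[
v\le1.51\delta,\qquad u\le0.365\,\rho_w|u'|,\qquad \mu_w(1+\rho_w+\rho_w^2)\le5\rho_w^3 .
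\]
\item For $e\le0.213\delta$, the function $kB$ is non-decreasing in $a$ and has positive derivative in $e$. There is $e_0<0.945r_*<0.213\delta$ such that $k_0B(0,e_0)=m/2$, where $k_0=e_0(1+e_0)$. We have $B(0,e_0)\ge2.528\delta^2$ if $m\le0.2$, and $B(0,e_0)\ge\max(1.914\delta^2,0.91)$ if $m\ge0.2$.
\item If $s\ge1/4$, $e\le e_0$ and $U\ge0$, then $U_a$ has the sign of $u'$ and $|U_a|\ge4\sqrt{jU}$.
\item On the two {\bf collars} $\{\frac14\le s\le0.33,\ e\le e_0,\ U\ge0\}$, put $x=kB/u\in[0,1]$. Then
\[
B\ge B_0,\qquad |u'|\ge4\lambda\sqrt{ju},\qquad k\le\chi xj,\qquad |U_a|\ge|u'|-\nu x\sqrt{ju},
\]
and $\lambda>(1+\chi x)\sqrt{1-x}+\nu x/4$, where
\[
\begin{array}{l|ccc}
&\lambda^2&\chi&\nu\\\hline
m\le0.2,\ a\le a_-&1.68-0.12/s&s/(0.64-s)&0\\
m\le0.2,\ a\ge a_+&1.68-0.12/s&0.51&1.3\\
m\ge0.2&3.5-0.525/s&s/(0.351-0.38s)&0.85
\end{array}
\]
\end{enumerate}
\end{proposition}

The neck is $\{a_-\le a\le a_+,\ e\le e_0,\ U\ge0\}$. By (2), $U<0$ on this strip just above $e_0$. On the walls $a=a_\pm$ we have $\chi\le1$. The numbers $e_0,k_0$ and the function $s$ always refer to the lighter primary.

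Now let $m\in(0,1)$ be arbitrary, and let $a=a_w$ be the wall nearer to the origin. The lobe at the origin is
\[
\mathcal L=\{a\le a_w,\ r\le\bar r,\ v^2\ge0\}.
\]
The next lemma shows that the neck and the two lobes make up the bounded Hill's region.

\begin{lemma}
We have $v^2<0$ on the arc $\{r=\bar r,\ a\le a_w\}$, and $\mathcal L$ meets the hyperbola $a=a_w$ exactly in the wall.
\end{lemma}

\begin{proof}
The function $v^2$ is convex in $\rho$ along the arc, convex in $e$ along the hyperbola, and negative at $-\bar r$. So it suffices to show that $v^2<0$ at the point $r=\bar r$, $a=a_w$. If $\rho\ge1-\bar r/2$ there, this follows from $\phi(\rho)\le\phi(1+\bar r)$. That covers $m\le1/2$, since then $a_w\le\frac34\bar r$.

In the remaining case, $\mu<1/2$ and $\rho\le1$. Then $v^2$ decreases along the hyperbola up to our point, so it is enough to know that $e>e_0$. At $r=1-\frac23\mu$ we have $r^2(r+\frac34\mu)<m$, which implies $\bar r\ge1-\frac23\mu$. Hence $e=\bar r-a_w\ge0.746\mu^{1/3}-\frac23\mu>e_0$.
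\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{The retrograde orbit}
Let $V=V_1+iV_2=\dot ze^{-i\theta}$ be the velocity in the polar frame. In this subsection the unit of length is $r_*$ and the unit of time is $1/n$. Then
\[
v^2=2/r-1+2\eps+\eps^2r^2+2W,\qquad W=\sum_{l\ge2}\zeta_lr^lP_l(\cos\theta).
\]

\begin{proposition}\label{prop:retro}
There is a symmetric periodic orbit $\gamma$, retrograde in both the rotating and the sidereal frame, of the form $r=r_0(\theta)$, $V=Y(\theta)=y(\theta)-ib(\theta)$, where these functions are $2\pi$-periodic and
\begin{gather*}
0.948\le r_0\le1.073,\qquad |y|\le0.0572,\qquad |Y'|\le0.082,\qquad b\ge0.939+\eps,\\
0.869+\eps\le b+2y'\le1.112+\eps,\qquad
b+y'-2\eps r_0\ge M(\eps):=\frac{0.9725-1.2354\eps^2}{1.014+1.1514\eps}.
\end{gather*}
\end{proposition}

\begin{proof}
Let $\varphi=-\theta$, let $\ell=r^2(\dot\varphi-\eps)$ be the clockwise sidereal angular momentum, and let $E=\ell^2/r-1+i\ell\dot r$. For $\ell>0$, the energy relation and the equations of motion are
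\begin{gather}
r=\frac{\ell^2}{1+\re E},\qquad \ell^2-1+2\eps\ell^2(\ell-1)=2\ell^2W-|E|^2,\label{eq:energy}\\
(1+\eps)\frac{dE}{d\varphi}-iE=\mathcal F:=G-\eps\Theta\,(iE+G),\label{eq:E}
\end{gather}
where
\[
\Theta=\frac{r^2-\ell}{\ell+\eps r^2},\quad G=\sum_{l\ge2}\zeta_lr^{l+1}g_l+G_1,\quad g_l=2\partial_\varphi P_l+ilP_l,\quad G_1=\frac{ir^2}{\ell^2}W_\varphi\im E .
\]

\emph{Majorants.} For $f=\sum\hat f_de^{id\varphi}$ put $\|f\|=\sum|\hat f_d|$. Write $f\prec(\alpha_0,\alpha_1)$ if the sums over even and over odd $d$ are at most $\alpha_0$ and $\alpha_1$. Such pairs multiply like $\alpha_0+\alpha_1\iota$ with $\iota^2=1$. The Fourier coefficients of $P_l(\cos\varphi)$ are non-negative with sum $1$, and at most $1/3$ for $l\ge4$. Hence $\|g_l\|\le2l$, and for $l\ge4$ the coefficients of $g_l$ have modulus at most $l$. Also $\|g_4\|<6.2$, and
\[
g_2=\tfrac i4\big(2+9e^{2i\varphi}-3e^{-2i\varphi}\big),\qquad
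g_3=\tfrac{3i}{16}\big(5e^{i\varphi}+e^{-i\varphi}+15e^{3i\varphi}-5e^{-3i\varphi}\big).
\]
The periodic solution of \eqref{eq:E} with right side $\zeta_2g_2$ is
\[
E_2=\zeta_2\Big(-\frac12+\frac{9\,e^{2i\varphi}}{4(1+2\eps)}+\frac{3\,e^{-2i\varphi}}{4(3+2\eps)}\Big).
\]
Consider the closed convex set of functions with real Fourier coefficients of the form
\[
E=E_2+c_1e^{i\varphi}+E_\perp,\qquad |c_1|\le0.027,\qquad E_\perp\prec(0.008,0.007),
\]
where $E_\perp$ has no term in $e^{i\varphi}$. On this set $E\prec(0.0309,0.034)$.

Write $\ell^2=1+\omega_2+\omega$ with $\omega_2=2\zeta_2P_2/(1+\eps)$. The function $\omega_2-\re E_2$ is non-negative and has norm at most $0.015$. If $\omega\prec(0.0045,0.0066)$, then Lemma~\ref{lem:param} gives
\[
r-1\prec(0.03,0.043),\qquad W-\zeta_2P_2\prec(0.00102,0.0022),\qquad |E|^2\prec(0.00212,0.00211).
\]
The energy relation reads
\[
(1+\eps)\omega=2\ell^2W-2\zeta_2P_2-|E|^2-\eps(2\ell^3-3\ell^2+1).
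\]
By these bounds it defines a self-map of the set of such $\omega$, and this map is a contraction. So $\ell$ and $r$ are continuous functions of $E$. We then obtain in turn
\begin{gather*}
r^3\prec(1.0985,0.137),\qquad r^4\prec(1.1373,0.1883),\qquad W_\varphi\prec(0.0153,0.0047),\\
G_1\prec(0.00076,0.00079),\qquad G-\zeta_2g_2\prec(0.0068,0.0127),\qquad \Theta\prec(0.0702,0.0879),\\
iE+G\prec(0.0675,0.0467),\qquad \mathcal F-\zeta_2g_2\prec(0.008,0.014).
\end{gather*}

\emph{The fixed point.} Equation \eqref{eq:E} says that $((1+\eps)d-1)\hat E_d=-i\hat{\mathcal F}_d$, and the right side is real by symmetry. The divisor has modulus at least $1$ for even $d$, and at least $2$ for odd $d\neq1$. Solving these equations therefore gives a new $E_\perp\prec(0.008,0.007)$.

For $d=1$ put $\varsigma=n\zeta_2$. The term $-3c_1\cos\varphi$ of $r^3$ contributes $-\frac{33}8\varsigma c_1$ to $-in\hat{\mathcal F}_1$. So the equation is $(1+\frac{33}8\varsigma)c_1=\mathcal R$, where $\mathcal R$ collects the following contributions:
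\begin{itemize}
\item the rest of the term $l=2$, at most $\frac{11}8(0.137-0.081)\varsigma=0.077\varsigma$;
\item the term $l=3$, at most $(\frac{15}{16}+\frac32\cdot0.1373)\,n\zeta_3\le\min(0.0131,0.286\varsigma)$;
\item the terms $l\ge4$, at most $0.0045$;
\item the terms with $G_1$ and with $\Theta$, at most $0.0043$ and $0.0063$.
\end{itemize}
In the last item we use that an odd coefficient of a real function is at most half the norm of its odd part. The sum is at most $0.027(1+\frac{33}8\varsigma)$ for every $\varsigma\ge0$, so the new $c_1$ is admissible too. The resulting self-map of our convex set is continuous. It is compact because the divisors tend to infinity. Schauder's theorem gives a symmetric periodic orbit with $|E-E_2|\le0.042$.

\emph{Pointwise bounds.} On this orbit, $-0.0649\le\re E\le0.0564$, $|\im E|\le0.0566$ and $0.99\le\ell\le1.014$. Since $\ell^2-1-\re E\ge-0.0531$, we have $0.948\le r\le1.073$. It follows that $-0.017\le r^2W_r\le0.0275$ and $rb=\ell+\eps r^2\ge1.06$. From $y=\im E/\ell$ and $b=\sqrt{(1+\re E)/r}+\eps r$ we get the bound on $y$ and $0.939\le b-\eps\le1.052$. The equations of motion give
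\[
rb\,y'=-\re E-r^2W_r,\qquad rb\,b'=(1-\eps r^2/\ell)\im E+rW_\theta .
\]
In this vector, $E-E_2$ contributes at most $0.042$. The function $E_2$ and the term $l=2$ together contribute at most $0.0354$, and the terms $l\ge3$ at most $0.0091$. So $|Y'|\le0.082$. Finally,
\[
b+y'-2\eps r=\frac{1-\eps^2r^3-r^2W_r}{\ell+\eps r^2}.
\]
This gives the last bound, as well as $0.9606\le b+y'-\eps\le1.0255$. The bound on $b+2y'=2(b+y')-b$ follows.
\end{proof}

In the original units $r_0\le1.073r_*<a_w$, by Lemma~\ref{lem:param}(1) and Proposition~\ref{prop:neck}(1). So $\gamma$ lies over the interior of $\mathcal L$.

\subsection{An inequality on the lobe}
We return to the original units.

\begin{lemma}\label{lem:lobe}
Let $v_1^2=v^2+T^2/5r^2$. Let $\omega=1/6$ for $r\le2/3$, and $\omega=0$ otherwise. On $\mathcal L$ we have $D>0$ and
\[
D\ge2.7\,rv_1+\omega\,T^2/r^2 .
\]
\end{lemma}

\begin{proof}
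Put $h=\rho^{-3}-1$. Since $|1-\rho|\le r$ and $\rho\ge\rho_w$, Proposition~\ref{prop:neck}(1) gives $\mu|h|\le5r$ on $\mathcal L$.

\emph{The wall.} Let $\Phi=\mu\rho h$, and let $\Phi_0$ be its value at $e=0$. On the wall $k\le j$, so $\rho\le1$ and $0\le\Phi\le\Phi_0\le5j$. Differentiating \eqref{eq:v} gives
\[
\rho D=-U_a-\frac U\rho+4\Phi k,\qquad \frac{T^2}{r^2}=\frac{4\Phi^2jk}{J^2},\qquad B_0=4j\Phi_0-u'-\frac{2u}{\rho_w}.
\]
Hence $4\Phi k/\rho\ge T^2/5r^2$. By Proposition~\ref{prop:neck}(1) and (4), $B\ge4j\Phi_0\ge\frac45\Phi^2$. Therefore
\[
J^2v_1^2=JU+\tfrac45\Phi^2jk\le ju\big(1+\chi x(1-x)\big).
\]
The same proposition gives
\[
\frac{-U_a-U/\rho}{\sqrt{ju}}\ge4\lambda(0.635+0.365x)-\nu x\ge2.7\big(1+\tfrac12\chi x(1-x)\big).
\]
The last inequality is quadratic in $x$, and holds for each of the three rows of constants at $s=1/4$. This proves the lemma on the wall.

\emph{The axis.} On both half-axes $\partial_r^2(rv^2)\ge6r$. So $D$ decreases in $r$, and so does $D^2-(2.7rv)^2$ as long as $D\ge0$ and $v^2\ge0$. The claim therefore propagates inwards from the wall, and from the first zero of $v^2$ on the negative axis, which is simple.

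\emph{Circles.} Fix $r$ and let $0\le\theta\le\pi$. We have $\partial_\theta T\ge-\mu|h|r\ge-5r^2$, so $\partial_\theta v_1^2$ has the sign of $T$. Moreover,
\begin{gather*}
D=K-3r^2-2\mu(g-1),\qquad g=\frac1{2\rho}+\frac{1-r^2}{2\rho^3}+\rho^2-1-r^2,\\
\partial_\theta D=\mu r\sin\theta\,\big(\rho^{-3}+3(1-r^2)\rho^{-5}-4\big).
\end{gather*}
If $h\ge3r^2$, then $\partial_\theta D\ge3(1-r^2)|T|\ge10\omega|T|$. So $D$ and $D-2.7rv_1-\omega T^2/r^2$ are non-decreasing in $\theta$. When $\theta$ decreases, we stay in $\mathcal L$ until we reach the axis or the wall, where the claim is known.

If $h\le0$, then $\partial_\theta D\le-4T$, so both functions are non-increasing in $\theta$. The claim follows from the one at $-r\in\mathcal L$.

If $0\le h\le3r^2$, we compare directly with $-r$. We have $\phi(\rho)-\frac32\le h/6$ and $\phi(1+r)-\frac32\ge r^2$, so $v^2(-r)-v^2\ge\mu r^2$. We have $g\le1$ and $g(-r)\ge1+r^2$, so $D-D(-r)\ge2\mu r^2$. Finally, $\mu r^2\le r^2(1-r^3)\le\frac13$ gives $T^2/r^2\le3\mu r^2$. Thus $v_1\le v(-r)$ and $D-\omega T^2/r^2\ge D(-r)$.
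\end{proof}

Since $a$ is non-decreasing along rays, the lemma shows that $\mathcal L$ is starshaped, and that $\partial_rv^2<0$ on $\mathcal L$.

\subsection{The monotone angle}
Over $\mathcal L$ define $f=f_1+if_2=V-Y(\theta)$. As $v$ decreases strictly along rays, $f$ vanishes exactly on $\gamma$. Put
\[
Q=r|f|^2\frac d{dt}\big(\theta+2\arg f\big).
\]

\begin{proposition}\label{prop:angle}
There is $c_0>0$ such that $Q\ge c_0|f|^2$ over $\mathcal L$.
\end{proposition}

\begin{proof}
The equation of motion is $r\dot V=-i(V_2+2r)V-\frac12(v^2+D)+iT$, and $r\dot Y=V_2Y'$. With a dot for the Euclidean inner product, this gives
\begin{equation}\label{eq:Q}
Q=Df_2+2Tf_1+(b-4r)\,f\cdot V+y(bf_1+yf_2)+2V_2(b'f_1+y'f_2).
\end{equation}

\emph{The region $r\le0.47\delta$.} Let $D_0,T_0$ be the values of $D,T$ at the point of $\gamma$ with the same $\theta$, and let $\Delta=r-r_0$. We use the units of Proposition~\ref{prop:retro}, in which the term $4r$ becomes $4\eps r$. The equations of $\gamma$ are
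\[
D_0=b(b-4\eps r_0)-y^2+2by',\qquad T_0=bb'-(b-2\eps r_0)y .
\]
Substituting them into \eqref{eq:Q} gives
\begin{align*}
Q={}&(b-2\eps r_0-2\eps r)|f|^2+2f_2(b'f_1+y'f_2)\\
&+2\eps\Delta\,(|Y|^2-v^2)+(D-D_0)f_2+2(T-T_0)f_1 .
\end{align*}
The Bernstein--Szeg\H o inequality $(\partial_\theta P_l)^2+l^2P_l^2\le l^2$ and \eqref{eq:v} give
\[
|\partial_r(D,2T)|\le2\eps^2r\Lambda,\qquad |\partial_r(v^2-2/r)|\le\tfrac23\eps^2r\Lambda,\qquad
\Lambda=3+2\mu\frac{(1-r_*r)^{-3}-1}{r_*r}.
\]
As a function of $r_*r/\delta$, the quantity $\Lambda$ is increasing and convex. It equals $3+6\mu$ at $0$, and it is at most $13$ at $0.49$ by \eqref{eq:five}. If $n\ge9.1$, the mean of $r_*r/\delta$ between $r_0$ and $r$, with weight $r\,dr$, is at most $0.37$. So the corresponding mean of $\Lambda$ is at most the number $\bar\Lambda$ in the table below. In the last row we simply use the maximum of $\Lambda$. With $L=\bar\Lambda\eps^2(r+r_0)$ we obtain
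\[
|(D-D_0,2T-2T_0)|\le L|\Delta|,\qquad \Delta\,(|Y|^2-v^2)\ge\Big(\frac2{rr_0}-\frac L3\Big)\Delta^2 .
\]
Also $2f_2(b'f_1+y'f_2)\ge(y'-|Y'|)|f|^2$. Completing the square in $\Delta$ yields
\[
\frac Q{|f|^2}\ge M(\eps)-0.082-M_1,\qquad M_1=2\eps r+\frac{L^2}{8\eps\,(2/(rr_0)-L/3)} .
\]
The number $M_1$ is largest for $r_0=1.073$ and $r=0.47n^{2/3}$. For these values it increases with $\eps$, whereas $M$ decreases. So it suffices to evaluate at the smallest $n$:
\[
\begin{array}{l|cccc}
&n\ge&\bar\Lambda&M-0.082\ge&M_1\le\\\hline
\mu\ge1/2&9.38&12.1&0.761&0.744\\
0.07\le\mu\le1/2&9.1&11.3&0.757&0.720\\
\mu\le0.07&8&4.8&0.741&0.524
\end{array}
\]

\emph{The region $r\ge0.47\delta$.} By compactness it suffices to prove $Q>0$. We take $\delta$ as the unit of length and keep the original time. Then $0.47\le r\le1$, and the velocities of Proposition~\ref{prop:retro} are multiplied by $n^{1/3}$. In particular $b\ge2.128$ and $|y|/b\le0.0563$.

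By Lemma~\ref{lem:lobe}, $\sqrt r\,(v+0.9r)$ decreases along rays. By Lemma~\ref{lem:param}(3) it is at most $1.128$. Hence $rv\le0.575$, and $v\ge0.8$ implies $r\le0.66$. Squaring the inequality of Lemma~\ref{lem:lobe} gives
\[
D^2\ge(2.7rv)^2+d^2T^2,\qquad d^2=\begin{cases}1.458,&v<0.8,\\1.458+1.565v^2,&v\ge0.8.\end{cases}
\]
Let $\alpha=v/b<1$ and $\Gamma=b+2y'-4r$. Note that $f_2>0$. We rewrite \eqref{eq:Q} as
\[
Q=Df_2+2f_1(T-V\cdot Y')+\Gamma\,f\cdot V+y(bf_1+yf_2).
\]
For $v>0$ put $A_1=f\cdot V/(vf_2)$ and $A_2=(bf_1+yf_2)/(vf_2)$. Then $f_1/f_2=\alpha A_2-y/b$. Since $bf_1+yf_2$ is the determinant of $V$ and $f$, we have $A_1^2+A_2^2=1+(f_1/f_2)^2$. Completing the square in $A_2$ shows that the vector $(A_1,\sqrt{1-\alpha^2}A_2)$ has length at most
\[
R=\frac{0.0563\,\alpha}{\sqrt{1-\alpha^2}}+\sqrt{1+\frac{0.0563^2}{1-\alpha^2}} .
\]
The Cauchy--Schwarz inequality now gives $Q\ge Df_2(1-p_0-R\|\mathsf P\|)$, where $\mathsf P=\begin{pmatrix}p_1&p_2\\0&p_3\end{pmatrix}$ and
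\[
p_0=0.1126\Big(\frac1d+\frac{|Y'|}{2.7r}\Big),\quad p_1=\frac{|\Gamma|}{2.7r},\quad
p_2=\frac{2\alpha|Y'|+|y|}{2.7r\sqrt{1-\alpha^2}},\quad p_3=\frac{2\alpha}{d\sqrt{1-\alpha^2}} .
\]
The operator norm is $\|\mathsf P\|=\frac12\sum_\pm\sqrt{(p_1\pm p_3)^2+p_2^2}$, and it increases with each entry. We have the following upper bounds.
\[
\begin{array}{l|cccccc|c}
&\alpha&p_0&p_1&p_2&p_3&R&p_0+R\|\mathsf P\|\\\hline
v<0.8&0.376&0.111&0.746&0.237&0.673&1.025&0.98\\
v\ge0.8,\ n\le10.5&0.574&0.089&0.602&0.320&0.721&1.042&0.98\\
v\ge0.8,\ n\ge10.5&0.466&0.089&0.711&0.279&0.590&1.032&0.94
\end{array}
\]
Thus $Q\ge0.02\,Df_2>0$. By continuity this also holds where $v=0$.
\end{proof}

\subsection{The disk}
We pass to the Levi-Civita double cover of the energy surface over $\mathcal L$. There $dZ/d\sigma=VZ$. Define
\[
F=\frac{dZ}{d\sigma}-X(Z),\qquad X(Z)=Y(\theta)Z .
\]
Then $F=fZ$, and $\frac d{d\sigma}\arg F=Q/|f|^2\ge c_0$.

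The field $X$ is only Lipschitz at $Z=0$, so we modify it there. Near $Z=0$ we have
\[
\frac d{d\sigma}\arg F=-\im\big(\bar\upsilon\,dX(\upsilon)\big)+O(|Z|),
\]
where $\upsilon$ is the unit vector along $dZ/d\sigma$. The leading term is linear in $dX$. It is uniformly positive both for $X$ and for $X_0=-ib(\pi)Z$. We interpolate from $X_0$ to $X$ in a very small disk, using a radial cut-off whose derivative with respect to $\log|Z|$ is small. Then $F$ is smooth and odd, it vanishes only on the lift $\tilde\gamma$ of $\gamma$, and $\arg F$ still increases at a uniformly positive rate. The reversal takes $F$ to $-\bar F$.

\begin{lemma}\label{lem:wall}
On the lift of the wall with $\re Z>0$ we have $\im F>0$. If in addition $\eta\ge0$ and $\xi'\le0$, then $\re F\le0$.
\end{lemma}

\begin{proof}
Let $v_w\le1.51\delta$ be the speed where the wall meets the axis. On the wall, $\tan^2\frac\theta2\le k/j\le x$ and $v^2\le v_w^2(1-x)$. So $|\theta|\le\pi/2$ and $v\le v_w\cos\frac\theta2$. Hence $\im F\ge|Z|(b-|y|-v_w)\cos\frac\theta2>0$.

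Now let $\eta\ge0$ and $\xi'\le0$. The direction of $Z$ is obtained from that of $\partial_\xi$, in the $z$-plane, by turning through an acute angle with sine $\sqrt{ae/\rho}$. So
\[
\re(Ve^{i\theta/2})\le v\sqrt{ae/\rho}\le\frac{a_wv_w}{1-a_w}\sin\frac\theta2 .
\]
The fraction is less than $1.8\delta$. Indeed, it is at most $v_w$ if $m\le1/2$, and at most $\sqrt{\mu/2\rho_w^3}<1.1$ otherwise. By symmetry $y(0)=0$, so $|y|\cos\frac\theta2\le2\max|Y'|\sin\frac\theta2$. Therefore
\[
\re(Ye^{i\theta/2})\ge(b-2\max|Y'|)\sin\tfrac\theta2\ge1.8\,\delta\sin\tfrac\theta2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:disk}
The set $\{F\in[0,\infty)\}$ is an embedded closed disk with boundary $\tilde\gamma$. It is disjoint from the walls, and it projects to a Birkhoff disk $\mathcal D$ for $\gamma$.
\end{proposition}

\begin{proof}
The set $\mathcal S=\{\im F=0\}$ is given by $(\re dZ/d\sigma)^2=rv^2-(\im X)^2$. The right side is positive near $Z=0$. Elsewhere it equals $r\big(v^2-(\im Ye^{i\theta/2})^2\big)$, and the bracket has negative derivative along rays. Each ray leaves the lobe either where $v=0$ or through a wall, and on the walls the bracket is negative by Lemma~\ref{lem:wall}. So $\mathcal S$ is the double of a smooth starshaped disk. It is therefore a smooth sphere, disjoint from the walls.

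The circle $\tilde\gamma=\{F=0\}$ cuts $\mathcal S$ into two disks, on each of which $F$ has constant sign. The deck transformation changes the sign of $F$, so it exchanges them. Their interiors are transverse to the flow because $\arg F$ has positive derivative.
\end{proof}

\subsection{Orbits that leave the neck}

\begin{lemma}\label{lem:exit}
Suppose that at $\tau=0$ an orbit is on the wall with $\re Z>0$, and that $\xi'\le0$. Then there is $\tau_1\ge0$ such that $\xi\ge0$ and $\xi'<0$ on $(0,\tau_1]$, and $\re F(\tau_1)\le0$.
\end{lemma}

\begin{proof}
If $\eta(0)\ge0$, take $\tau_1=0$ and use Lemma~\ref{lem:wall}. Otherwise put $w=-\xi'$ and $N=\eta'$. Follow the orbit as long as $\eta<0$, $\xi>0$, $w\ge0$ and $e\le e_0$. By \eqref{eq:ell} and Proposition~\ref{prop:neck},
\[
w'=\tfrac12\sqrt j\,|U_a|-2JN,\qquad N'=\tfrac12U_\eta+2Jw>0 .
\]
We first show that the last two conditions cannot fail. Let $m_0=\min(m,\mu)$.

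\emph{The bound $e\le e_0$ persists.} Let $I=\int_0^\tau2J\max(N,0)\,d\tau$. Put $e_*=0$ if $m\le1/2$, and $e_*=e_0$ otherwise. By \eqref{eq:uB}, $-U_a(a,e)\ge-U_a(a,e_*)$. Hence
\[
\big((w+I)^2\big)'\ge w\sqrt j\,|U_a|\ge\frac d{d\tau}U(a,e_*).
\]
Since $k_0B(a,e_0)\ge m_0/2=u(a_w)$ for all $a$, in both cases we get
\begin{equation}\label{eq:impulse}
(w+I)^2\ge U(a,e_0).
\end{equation}
If the orbit reaches $e=e_0$, then $N\le0$ up to that time, so $I=0$. Then \eqref{eq:impulse} forces $N=0$, and $e$ decreases afterwards.

\emph{The speed $w$ stays positive.} On the collar, Proposition~\ref{prop:neck}(4) gives
\begin{equation}\label{eq:convex}
\tfrac12\sqrt j\,|U_a|>2J\sqrt U,
\end{equation}
so $w'>0$ there. To go further, let $G(\eta)=\int_0^{|\eta|}2k\,d\eta$. It is at most $G_0=\frac43k_0^{3/2}$. By Proposition~\ref{prop:neck}(3),
\[
(w-G)'=\tfrac12\sqrt j\,|U_a|-2jN\ge0 .
\]
On the collar this derivative is at least $\frac12\sqrt j\,|u'|(1-1/\lambda)$, because $\nu\le2$. Since $w-G+G_0\ge w$, at the far end of the collar we have
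\[
\frac{(w-G+G_0)^2}{2m_0}\ge\int_{1/4}^{0.33}\Big(1-\frac1\lambda\Big)ds\ge
\begin{cases}0.0086,&m_0\le0.2,\\0.0172,&m_0\ge0.2.\end{cases}
\]
Here we applied the trapezoid rule to the concave integrand. By Proposition~\ref{prop:neck}(2), $G_0^2/2m_0$ is at most $0.0069$ and $0.0159$, respectively. So $w-G$ is positive at that point, and it does not decrease afterwards.

Therefore the orbit reaches $\eta=0$ or $\xi=0$ at a finite time $\tau_1$, with $w>0$. If $\eta(\tau_1)=0$, then $\re X=0$ and $\re F<0$.

\emph{The case $\xi(\tau_1)=0$, $\eta(\tau_1)<0$.} Let $b_1=v(-e_0)$. We have $e_0<r_0(\pi)$ by Lemma~\ref{lem:param}(4) and Propositions~\ref{prop:neck}(2) and~\ref{prop:retro}. So $b_1>b(\pi)$. We claim that $4J/(1+2e)\le b_1$ along the orbit. The left side is at most $\min(4r,1+2e)$, and $1+2e<1.34$.
\begin{itemize}
\item If $m\ge1/2$, then $b_1>2.128\delta>1.34$.
\item If $0.2\le m\le1/2$, then $b_1^2=3B(0,e_0)>1.34^2$.
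\item If $m\le0.2$, then $b_1^2=3B(0,e_0)\ge(2.753\delta)^2$ and $e_0\le k_0\le0.198\delta$. So $4r\le2.752\delta$.
\end{itemize}
Since $2J|d\eta|=4J|d\sqrt k|/(1+2e)$, the claim gives $I\le b_1(\sqrt{k_0}-\sqrt k)$ at $\tau_1$. By \eqref{eq:impulse}, $w+I\ge b_1\sqrt{k_0}$ there. Hence $w\ge b_1\sqrt k$, which means $-V_2\ge b_1$. So $\re F=\sqrt r\,(V_2+b(\pi))<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Propositions~\ref{prop:retro} and~\ref{prop:disk} to each primary. An orbit in $\Sigma_i\setminus\gamma_i$ meets $\mathcal D_i$ exactly when $\arg F\in\pi\mathbb Z$. This angle increases at a uniformly positive rate, which proves (1).

Suppose that an orbit leaves the wall at time $\tau_-$ and returns at $\tau_+>\tau_-$ without meeting $\mathcal D_i$. Lift it so that it starts with $\re Z>0$. By Lemma~\ref{lem:wall}, $\arg F\in(0,\pi)$ throughout, and the lift ends with $\re Z>0$. By Lemma~\ref{lem:exit}, $\xi'<0$ on some interval $(\tau_-,\tau_1]$ with $\arg F(\tau_1)\ge\pi/2$. Applied to the reversed orbit, the same lemma shows that $\xi'>0$ on some interval $[\tau_2,\tau_+)$ with $\arg F(\tau_2)\le\pi/2$. The signs of $\xi'$ force $\tau_1<\tau_2$. This contradicts the monotonicity of $\arg F$ and proves (2).

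By (1) and (2), an orbit with only finitely many crossings in one time direction eventually stays in $\mathcal N$. It therefore converges to $\mathcal K$. By \eqref{eq:convex}, an orbit tangent to a wall lies outside $\mathcal N$ just before and just after the tangency. Hence $\mathcal K$ lies in the interior of $\mathcal N$. Moreover, the points that first leave through the left wall and those that first leave through the right wall form disjoint, non-empty open subsets of $\mathcal N$. Since $\mathcal N$ is connected, some orbit never leaves it, and so $\mathcal K\ne\emptyset$.
\end{proof}

\subsection{Equal masses}
\begin{proof}[Proof of Theorem~\ref{thm:equal}]
Use the time $\tau/4$, and put $\psi=\xi-\pi/2$, $P=\psi'$, $N=\eta'$ and $S=\sinh\eta$. Then $P'=\mathsf f+\mathsf gN$ and $N'=-\mathsf k-\mathsf gP$, where
\begin{gather*}
\mathsf f=\sin\psi\cos\psi\,(4C-2\sin^2\psi),\qquad \mathsf g=2\cosh^2\eta-2\sin^2\psi,\\
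\mathsf k=S\,(4C\cosh\eta-8-2\cosh^3\eta).
\end{gather*}
Let $h=17-4C=16\min u$. By \eqref{eq:table}, $0<h\le2.176$.

\emph{Localization.} On the axis $v^2$ is convex, so $u/jB_0\le0.977$ throughout the neck. By Lemma~\ref{lem:kappa} and \eqref{eq:Psi}, inequality \eqref{eq:convex} holds wherever $3.7(1-h/16u)>1.1^2$. At a maximum of $|\psi|$ on $\mathcal K$ it must fail. So $16u\le1.486h$ on $\mathcal K$, which gives
\[
\sin^2\psi\le0.0717,\qquad S^2\le0.3081h\le0.671,\qquad N^2\le1.486h,\qquad \mathsf f^2\le8.3h .
\]
In this range
\begin{gather*}
\mathsf f_\psi\ge12.3,\qquad |\mathsf g_\psi|\le1.04,\qquad 1.85\le\mathsf g\le3.35,\\
0\le\mathsf g-\eta\mathsf g_\eta\le2,\qquad 0\le\mathsf k_\eta-\mathsf k/\eta\le7.1 .
\end{gather*}
Let $G=S\cosh\eta-0.4\eta$. Then $0.6\le G/\eta\le1.02$ and $G/S\le0.93$. The functions $z_1=\mathsf f+1.4N$ and $z_2=P-G$ satisfy
\[
z_1'=(\mathsf f_\psi-1.4\mathsf g)z_2+\mathsf e,\qquad z_2'=z_1-2N\sin^2\psi,
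\]
where
\[
\frac{\mathsf e}S=11.2+1.12\frac{\eta\cosh^2\eta}S-1.6C\Big(\cosh\eta+\frac\eta S\Big)-(8C+3.2-8\sin^2\psi)\frac GS\sin^2\psi .
\]
We have $2\le\cosh\eta+\eta/S\le2+S^2/3$ and $1+0.72S^2\le\eta\cosh^2\eta/S\le1+S^2$. The last term has modulus at most $1.002h$. Hence $|\mathsf e|\le2.7|S|\le1.5\sqrt h$. Also $\mathsf f_\psi-1.4\mathsf g\ge2.75^2$.

At a maximum of $|z_1|+2.75|z_2|$ on $\mathcal K$, the corresponding combination $\pm z_1\pm2.75z_2$ has zero time derivative. It follows that on $\mathcal K$
\begin{equation}\label{eq:z}
|z_1|+2.75|z_2|\le\max_{\mathcal K}\big(|\mathsf e|/2.75+2|N|\sin^2\psi\big)\le0.73\sqrt h .
\end{equation}
Put $\Phi_0=N^2+\eta\mathsf k$ and $\Phi=N^2-\eta N'=\Phi_0+\mathsf g\eta P$. Since $\mathsf k/\eta$ increases with $|\eta|$, the energy relation gives $\Phi_0\ge\max(N^2+4.82S^2,\,h-P^2)$. By \eqref{eq:z}, $|P|\le\min(1.16,\,0.76\sqrt{\Phi_0})$.

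If $\eta P\ge0$, then $\Phi\ge\max(\Phi_0,0.92h)$. Writing $\mathsf f=z_1-1.4N$, we get $|\mathsf f\eta|\le0.59\Phi$.

If $\eta P<0$, then $|z_2|\ge|P|+0.6|\eta|$. So $|\eta P|\le0.0295h$ and $|z_1\eta|\le0.081h$. Therefore $\Phi\ge\max(0.89\Phi_0,0.83h)$, and again $|\mathsf f\eta|\le0.59\Phi$.

\emph{Hyperbolicity.} Since $\Phi>0$, a vector tangent to $\Sigma$ along $\mathcal K$ has a unique representative modulo the flow direction with $(d\eta,dN)=\varrho\,(\eta,N)$. Put $x_1=d\psi$ and $x_2=dP-\mathsf g\,d\eta$. The energy relation gives $\varrho\Phi=\mathsf fx_1-Px_2$, so $(x_1,x_2)$ are coordinates on the normal bundle of the flow. Let
\[
\mathsf m=\eta^2(\mathsf k_\eta-\mathsf k/\eta)-(\mathsf g-\eta\mathsf g_\eta)\eta P .
\]
Linearizing the equations gives a traceless system for $(x_1,x_2)$ with off-diagonal entries
\begin{align*}
a_{12}&=\frac{\Phi_0^2+\mathsf mP^2}{\Phi^2}\ge\frac{\Phi_0^2-2|\eta P^3|}{\Phi^2}>0,\\
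a_{21}&=\mathsf f_\psi+\mathsf g_\psi\Big(N-\frac{2P\mathsf f\eta}\Phi\Big)-\frac{(\mathsf m+\mathsf g^2\eta^2)\,\mathsf f^2}{\Phi^2}
\ge12.3-3.3-18.4\cdot0.59^2-0.72>0 .
\end{align*}
So $(x_1x_2)'=a_{12}x_2^2+a_{21}x_1^2$ is positive definite. By the cone criterion, $\mathcal K$ is a hyperbolic set.

If the maximal invariant set of an isolating neighborhood is hyperbolic, then the maximal invariant set of that neighborhood for any nearby flow is orbit equivalent to it \cite{FH}. Hence the orbit structure of $\mathcal K$ does not depend on $c$. As $h\to0$, the set $\mathcal K$ shrinks to $L_1$. At energies slightly above $H(L_1)$, the Lyapunov orbit is the only orbit that stays near $L_1$ \cite{C}. So $\mathcal K$ is a single periodic orbit for all $c$. The last assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Appendix}
We prove Proposition~\ref{prop:neck}. First we note that, for every $m\in(0,1)$,
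\begin{equation}\label{eq:five}
\mu(3-3r+r^2)\le5(1-r)^3\qquad\text{if }0\le r\le0.49\delta .
\end{equation}
Indeed, $\mu\le1-8.49r^3$. With this value in place of $\mu$, the difference of the two sides has second derivative at least $28$. At $r=0.3$ its value exceeds $0.026$ and its slope has modulus less than $0.5$.

From now on $m\le1/2$. We have $u''=2K+12j+6\beta a>0$ and $u'(0)<0\le u'(1/2)$. So $u$ attains its minimum at a point $p\in(0,1/2]$. Put $s_0=s(p)>0$. The function $u$ is affine in $(m,K)$, and $\bar K$ is concave. We will use several times that an affine inequality which improves with $K$ need only be checked, with $K=\bar K$, at the ends of an interval of masses.

\begin{lemma}\label{lem:s0}
We have $s_0\le0.15$. For $m\le0.005,\,0.025,\,0.07$ we have $s_0\le0.069,\,0.105,\,0.131$, respectively.
\end{lemma}

\begin{proof}
Let $m\le0.15$, $r=\bar r$ and $a=r/(1+0.68r)$. Then
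\[
v^2(a)-v^2(-r)=1.36m-\frac{r^3(2+0.68r)}{1+0.68r}\Big(\frac{0.68}{1+0.68r}-\frac{0.64\mu}{(1+r)(1-0.32r)}\Big).
\]
The bracket is positive for $r\le0.43$. So $s_0\le0.68\,a(1-a)$, and \eqref{eq:table} gives the stated bounds. On the mass intervals $[0.15,0.2]$, $[0.2,0.27]$, $[0.27,0.35]$, $[0.35,0.5]$ take $a=0.335$, $0.375$, $0.41$, $0.45$, respectively. By \eqref{eq:table}, $u(a)\le0.3m$ at both ends of each interval.
\end{proof}

\begin{lemma}\label{lem:kappa}
Let $\kappa=27/16,\,2.1,\,2.55,\,3,\,3.5,\,3.7$ for $m\ge0,\,0.005,\,0.025,\,0.07,\,0.2,\,0.5$, respectively. On $[0,1]$ we have
\[
\Pi:=2ju''-j'u'\ge16\kappa j^2,\qquad u'^2\ge16\kappa j\,(u-u(p)).
\]
\end{lemma}

\begin{proof}
With $t=1-2a$ we have $16j^2=(1-t^2)^2$ and
\[
\Pi=C-\tfrac32t^2+t^4-\tfrac14\beta t(13-3t^2).
\]
If $\beta t\le0$, this is at least $C(1-t^2)^2$, and $C\ge\kappa$. It remains to check $t\in[0,1]$ at the smallest mass of each range. For $m=0$ we get $\Pi\ge a^2(27-38a+16a^2)\ge27j^2$. For the next four masses, $C-\kappa\ge1.008,\,0.727,\,0.474,\,0.212$, whereas
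\[
\tfrac14\beta t(13-3t^2)-(2\kappa-\tfrac32)t^2+(\kappa-1)t^4\le0.95,\ 0.67,\ 0.44,\ 0.18 .
\]
Finally, the derivative of $u'^2/j-16\kappa u$ is $u'(\Pi-16\kappa j^2)/j^2$. So this function is smallest at $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:neck}]
(1) Write $u=u(p)+(a-p)^2S$. Comparing coefficients gives $S=S_0+(3-2p-2m)a-a^2$. The conditions $u(0)=2m$ and $u(1)=2\mu$ give
\[
S_0=\frac{2m(1-s_0)}{p^2},\qquad \frac m{p^3}=\frac{3-3p+p^2}{1-2p+p^2+2p^3-p^4-s_0(1-2p)} .
\]
For $s_0\le0.15$ and $p\le1/2$, these formulas imply $3p^3\le m\le4.9p^3$ and $S_0\ge6p$. Hence $1\le S/S_0\le1+a/2p$. If $a=p(1\pm d)$, then $d^2S/S_0=(s-s_0)/(1-s_0)$. So $0.294\le d\le\frac12$ at $a_-$, $0.268\le d\le\frac12$ at $a_+$, and $d\le0.5745$ on the collars. This gives the bounds on $a_\pm$.

For $a\le1/2$ we have $u(1-a)\ge u(a)$. So, of two points with the same value of $s$, the left one has the smaller $j$. At $a_\pm$ we therefore get $j\ge\frac38p$ and $v^2=m/2j\le(1.51\delta)^2$.

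At $a_\pm$ we also have $|(a-p)S'|\le S/4$, and so $|a-p||u'|\ge1.75(1-4s_0)u$. Moreover, $\rho_w\ge(1+d)p$ and $d\le0.5424\sqrt{1-4s_0}$. Thus
\[
\frac u{\rho_w|u'|}\le\frac d{1.75(1+d)(1-4s_0)}\le0.365 .
\]
The last inequality in (1) is \eqref{eq:five} at $a_-$. At $a_+$ it follows from $a_+\ge1.268p$ and $m\le4.9p^3$.

(2) By \eqref{eq:table}, $K-2m\ge1.914\delta^2$. Also $K-2m\ge2.666\delta^2$ if $m\le0.2$, and $K-2m\ge0.912$ if $m\ge0.2$. The monotonicity follows from \eqref{eq:uB}, which gives $\partial_e(kB)\ge K-2m-9e^2-4e^3$. At $e=0.945r_*$ we use $n\ge9.38$ to get
\[
\frac{U(0,e)}{2m}\le\frac{1+e}2\Big(2-0.945(1-2\eps)+0.945^3(\eps^2+2\zeta_2)\Big)\le0.749<\frac34 .
\]
Since $U(0,e)=2m-kB$, the number $e_0$ exists. Finally, $B(0,e_0)\ge K-2m-3e_0^2$, and $B(0,e_0)\ge K-2m$ if $m\ge0.2$.

(4) On the collars and in the neck $a\ge\delta/4$. There the large bracket in \eqref{eq:uB} is at least $\delta(0.105-0.234\delta+0.8\delta^2)>0$, so $B\ge B_0$. By Lemma~\ref{lem:kappa}, $u'^2\ge16ju\,\kappa(1-s_0/s)$. By Lemma~\ref{lem:s0}, $\kappa(1-4s_0)\ge1.2$ for all $m$. This gives the stated $\lambda$.

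Put $v_0^2=u/j$. It remains to bound $v_0^2/B_0$ by $\chi$, and, on the right collar, $\beta(6j+3e)v_0/B_0$ by $\nu$. On the left collar $|U_a|\ge|u'|$, so no condition on $\nu$ arises. From \eqref{eq:uB},
\[
\frac{v_0^2}{B_0}\le\frac{v_0^2}{K-2m}=\frac s{g(a)-s},\qquad g(a)=(1-a)^2+\frac{a^3(3-2m-a)}{2m}.
\]

Let $m\le0.2$. Then $g\ge0.64$ on $[0,\frac12]$, which settles the left collar. On the right collar $0.746\delta\le a\le1.092\delta$. So $j\ge0.39\delta$, $v_0^2\le1.7\delta^2$ and $B_0\ge3.37\delta^2$, which gives $\chi=0.51$. Also $B_0/\beta\ge2.66\delta^2+3j^2$, and
\[
(6j+3e)v_0\le4.88\sqrt{\delta^3j}+0.84\delta^2\le1.3\,(2.66\delta^2+3j^2).
\]

Let $m\ge0.2$. Checking $m=0.2$ and $m=0.5$ shows that $s(1/3)<1/4$ and $s(0.272)<0.33$. By convexity, $a\le\frac13-0.766(s-\frac14)$ on the left collar. Hence
\[
g\ge(1-a)^2+a^3(2-a)\ge0.506+0.62(s-\tfrac14).
\]
This gives $\chi$ on the left collar. The same bound holds on the right collar, where $j$ is larger. There $B_0\ge K-2m+0.4\beta\ge1.15$. Also $6\beta jv_0\le2.44\beta\sqrt m\le0.655$ and $3\beta ev_0\le0.273\sqrt{B_0}$. So $\nu=0.85$ is admissible.

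Since $\sqrt{1-x}\le(\frac32-x)/\sqrt2$, we have
\begin{equation}\label{eq:Psi}
\max_{0\le x\le1}\Big((1+\chi x)\sqrt{1-x}+\frac{\nu x}4\Big)\le\frac1{\sqrt2}\Big(\frac32+\frac{(\frac32\chi-1+\nu/\sqrt8)^2}{4\chi}\Big).
\end{equation}
The left side is convex in $s$, and $\lambda$ is concave in $s$. So we need only compare them at $s=1/4$ and $s=0.33$. For the three rows, the right side is at most $(1.062,1.121)$, $(1.079,1.079)$ and $(1.167,1.334)$. The values of $\lambda$ are at least $(1.095,1.147)$, $(1.095,1.147)$ and $(1.183,1.381)$.

(3) For $a\le a_-$ we have $-U_a\ge-u'\ge4\sqrt{ju}$. For $a\ge a_+$ fix $e\le e_0$. Since $e\le a$, the function $U$ is convex in $a$. At the first point with $a\ge a_+$ and $U\ge0$ we have $U_a>0$ and $U_a\ge4\sqrt{jU}$. This follows from (4) if that point is on the wall, and from convexity otherwise. By \eqref{eq:uB},
\[
2jU_{aa}-j'U_a=\Pi-\beta j'e(6j-3e-2e^2)\ge16j^2 .
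\]
Here we use $\Pi\ge27j^2$ and $j'e\le j$ for $a\le1/2$, and $\Pi\ge2.4$ for $a\ge1/2$. So $U_a^2/j-16U$ is non-decreasing from that point on, which completes the proof.
\end{proof}

\end{document}
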